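\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\hs}{\widehat{\mathfrak{s}}}
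\newcommand{\e}{\varepsilon}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\HDS}{H_{\mathrm{DS}}}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\hgt}{ht}

\title{Surface defects from translations of $\W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Counting $G$-instantons with a reduction to a parabolic subgroup $P$ along a line gives the partition function of pure gauge theory with a surface defect. For every simple group $G$ and every $P$, we prove that this function is the norm of a Whittaker vector of a $\W$-algebra whose nilpotent element is principal in the dual Levi subalgebra. At instanton number zero this gives, in all types, the finite AGT relation conjectured by Braverman, Feigin, Finkelberg and Rybnikov.

The proof tensors the $\W$-algebra with a level one affine vertex algebra. The resulting coset does not depend on $P$, which allows us to pass from one parabolic subgroup to another.
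\end{abstract}

\maketitle

\section{Motivation and Results}

Let $P$ be a parabolic subgroup of a simple, simply-connected complex group $G$. Fix a maximal torus and a Borel subgroup $T_G\subset B\subset P$, and let $L\supset T_G$ be the Levi factor of $P$. Write $\ft$ for the Lie algebra of $T_G$, and $\Lambda\supset\Lambda_L$ for the coroot lattices of $G$ and $L$.

A \emph{parabolic bundle} is a $G$-bundle on $\PP^2$, trivialized along the line at infinity $\ell_\infty$, with a reduction to $P$ along the $x$-axis $\ell_0$ which is standard at $\infty=\ell_0\cap\ell_\infty$. Its degree $\theta$ lies in
\[
\Theta=\Lambda/\Lambda_L\oplus\Z\delta .
\]
The first component is the degree of the reduction, and the coefficient $d(\theta)$ of $\delta$ is the instanton number. The moduli space has an Uhlenbeck partial compactification $\mathcal U^\theta_{G,P}$ \cite{BFG}, acted on by $T=(\C^*)^2\times T_G$. The coefficients of the partition function are the equivariant volumes \cite{Br}
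\[
Z^P_\theta(\e;a)=\int_{\mathcal U^\theta_{G,P}}1,\qquad \e=(\e_1,\e_2),\quad a\in\ft .
\]
They are rational functions. We always take $\e_1,\e_2\neq0$ with $\e_1/\e_2\notin\Q$.

The AGT correspondence \cite{AGT} predicts an algebraic expression for these volumes. Let $\fs$ be the simply-laced Lie algebra, with diagram automorphism $\sigma$ of order $r$, whose twisted affine algebra $\hs$ is Langlands dual to the affinization of $\fg=\mathrm{Lie}\,G$. In types $ADE$ we have $\fs=\fg$ and $r=1$, while $B_n,C_n,F_4,G_2$ give $A_{2n-1},D_{n+1},E_6,D_4$. In all cases $\fs^\sigma$ is the Langlands dual $\check\fg$. The group $L$ determines a $\sigma$-stable Levi subalgebra $\fl\subset\fs$. Let $f$ be the sum of its negative Chevalley generators and set
\[
\W^P_\e=\W^{\kappa}(\fs,f),\qquad \kappa+h^\vee_{\fs}=-\e_2/\e_1 .
\]
This is the affine vertex algebra if $P=B$ and the principal $\W$-algebra if $P=G$.

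In the $\sigma$-twisted Ramond sector, $\W^P_\e$ has a $\Theta$-graded Verma module $M^P_\e(a)$. In each simple degree there is one positive generating mode of largest conformal weight. The Whittaker vector $w=\sum_\theta w_\theta$ is fixed by these modes and killed by the other positive generating modes. Its norm has coefficients $\Psi^P_\theta(\e;a)=w^*(w_\theta)$, where $w^*$ is the analogous covector. Precise definitions are in Sections \ref{sec:verma} and \ref{sec:whittaker}.

\begin{theorem}\label{thm:main}
For every $G$, $P$ and $\e$ there is a character $\tau\colon\Theta\to\C^*$, independent of $a$, such that
\[
Z^P_\theta(\e;a)=\tau(\theta)\,\Psi^P_\theta(\e;a)\qquad\text{for all }\theta .
\]
\end{theorem}
\noindent
The proof is completed in Section \ref{sec:proof}. The character $\tau$ disappears after rescaling the eigenvalues that define $w$.

\begin{corollary}\label{cor:finite}
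The generating function of the equivariant volumes of the spaces of based quasi-maps $\PP^1\to G/P$ is the norm of a Whittaker vector in a Verma module, of central character $a/\e_1$, over the finite $\W$-algebra $U(\check\fg,f)$.
\end{corollary}
\begin{proof}
For $d(\theta)=0$ the space $\mathcal U^\theta_{G,P}$ is the space of based quasi-maps. The Zhu algebra of $\W^P_\e$ in our sector is $U(\check\fg,f)$, by \cite{DK} for $r=1$ and \cite{Ge} in general. It acts on the part of $M^P_\e(a)$ with $d(\theta)=0$, which is the finite BRST reduction of a Verma module of $\check\fg$ with central character $a/\e_1$. By Proposition \ref{prop:branching} this part is a highest weight module with a PBW basis, so it is a Verma module in the sense of \cite{BGK}. Now restrict Theorem \ref{thm:main} to $d(\theta)=0$.
\end{proof}

For $P=B$, Theorem \ref{thm:main} is due to Braverman \cite{Br}, and we use his result. For $P=G$ it was formulated for all groups in \cite{KMST}, and proved in type $A$ in \cite{MO,SV} and in types $ADE$ in \cite{BFN}. Our concern is the intermediate case $B\neq P\neq G$. There Braverman, Feigin, Finkelberg and Rybnikov \cite{BFFR} conjectured Corollary \ref{cor:finite} and proved it in type $A$; see also \cite{Na}. The affine version is discussed in \cite{BFFR,Wy,KT,Ta}, and Negu\c{t} \cite{Ne} made progress on its $K$-theoretic form in type $A$. To our knowledge the intermediate case was open outside type $A$, even for $d(\theta)=0$. The conjecture in \cite{BFFR} also asks for a geometric action on intersection cohomology. We prove the identity of partition functions and do not construct that action.

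Our method comes from Creutzig and Nakatsuka \cite{CN}. They tensor a BRST reduction with an integrable affine vertex algebra, move the integrable factor inside the reduction by the translation property of \cite{ACF}, and decompose under the diagonal coset, on which the reduction has no effect. We do this for Verma modules and for all $f$ as above. With $U$ the basic representation of $\hs$, the outcome is
\begin{equation}\label{eq:branching}
M^P_\e(a)\otimes U\simeq\bigoplus_{k\in\Lambda}M^P_{\e'}(a+\e_1k)\otimes M^G_{\e''}(a+\e_2k),
\end{equation}
where
\[
\e'=(\e_1,\e_2-\e_1),\qquad \e''=(\e_1-\e_2,\e_2).
\]
The second factor is the same for all $P$. Poles must cancel between the summands, and this ties the residues of $\Psi^P$ to those of $\Psi^G$. The same cancellation takes place for parabolic bundles on the blown-up plane. We can therefore carry Braverman's theorem from $B$ to $G$, and then from $G$ to any $P$.

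The geometric half follows Nakajima and Yoshioka \cite{NY}. The link between their blow-up equations and decompositions like \eqref{eq:branching} was found for $\mathfrak{sl}_2$ in \cite{BFL} and developed in \cite{ACF,BFT}. Determining a conformal block by its residues goes back to Zamolodchikov \cite{Za}.

The argument also gives a determinant formula, which for $P=B$ is that of Kac and Kazhdan \cite{KK}. Let $\Gamma_\theta$ be the Gram matrix of $M^P_\e(a)$ in degree $\theta$ and $p(\theta)$ its size. For a root $\alpha$ of $G$ and $b=(\alpha,n)$ with $n\in\Z$, let $b^\vee$ be the corresponding affine coroot.

\begin{theorem}\label{thm:det}
Up to a nonzero factor independent of $a$,
\[
\det\Gamma_\theta=\prod_{b=(\alpha,n)}\ \prod_{m\geq1}\bigl(\alpha(a)-m\e_1-n\e_2\bigr)^{p(\theta-mb^\vee)},
\]
where $b$ runs over the positive real affine roots that are not roots of $L$.
\end{theorem}
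\noindent
This is proved together with Theorem \ref{thm:main}.

\section{Verma modules over $\W$-algebras}\label{sec:verma}

\subsection{Notation}
Let $\Delta$ and $W$ be the root system and Weyl group of $G$. Normalize the form on $\ft$ so that $N(k)=(k,k)/2$ equals $1$ on short coroots, and put $r_\alpha=N(\alpha^\vee)$. Let $\fh\subset\fs$ be the Cartan subalgebra, $\beta_j$ the simple roots, and $\langle\,,\rangle$ the form with $\langle\beta_j,\beta_j\rangle=2$. We identify $\ft$ with $\fh^\sigma$ so that the $\beta_j$ project to the simple coroots of $G$. Then $(\,,)=r\langle\,,\rangle$ on $\ft$. Let $\pr$ be the orthogonal projection of $\ft$ onto $\fz=\Lambda_L^\perp$, and put $\pr\delta=0$.

The loop degrees of $\hs$ lie in $\frac1r\Z$, and $\delta$ corresponds to $\frac1r$. The real roots are $b^\vee=\alpha^\vee+nr_\alpha\delta$ for $b=(\alpha,n)\in\Delta\times\Z$. The simple roots outside $\Lambda_L$ form a basis of $\Theta$, the \emph{simple degrees}. They span a monoid $\Theta_+$, which orders $\Theta$. \emph{All inequalities between degrees are taken in $\Theta$.} A vector of a highest weight module has degree $\theta$ if its weight lies $\theta$ below the highest one.

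Let $\cL=L_1(\fs)$. The basic representation $U$ is a $\sigma$-twisted $\cL$-module with highest weight vector $u_0$. Over the twisted Heisenberg algebra it is a sum $\bigoplus_{k\in\Lambda}U_k$ of irreducible Fock modules \cite{Kac}. Here $U_k$ has $\ft$-weight $k$ and begins in degree
\[
\theta_k=N(k)\delta-k .
\]

A prime divisor of $\ft$ is \emph{integral} if it is one of the hyperplanes
\[
H_{\alpha,m,n}=\{\alpha(a)=m\e_1+n\e_2\},\qquad\alpha\in\Delta,\quad m,n\in\Z .
\]
It is \emph{resonant} (for $P$ and $\e$) if it can be so written with $m>0$ and $(\alpha,n)^\vee>0$.

\subsection{The BRST complex}\label{sec:BRST}
We recall facts from \cite{KW,DK}. Let $(e,2x_0,f)$ be the principal triple of $\fl$, and grade $\fs=\bigoplus\fs_j$ by $\mathrm{ad}\,x_0$. The complex $(\cC,\sd)$ is generated by $V^\kappa(\fs)$, ghosts $\psi,\psi^*$ for $\fs_{>0}$, and neutral fields $\Phi$ for $\fs_{1/2}$. As a complex it is $\cC_+\otimes\cC_-$. The factor $\cC_+$ is generated by the $\psi$ and $\sd\psi$ and has cohomology $\C$. The factor $\cC_-$ is generated by $\psi^*$, $\Phi$ and currents $\hat J^x$ for $x\in\fs_{\le0}$. Its conformal weights are non-negative, its weight spaces are finite-dimensional, and its cohomology is $\W^P_\e\subset\cC_-^0$. The Miura map sets $\hat J^x=0$ for $x\in\fs_{<0}$.

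Define the \emph{symbol} $\sym\colon\cC\to\C[f+\fs^e]$ by passing to the $C_2$-algebra, setting $\psi,\psi^*,\Phi$ to zero, and restricting polynomials on $\fs$ to the Slodowy slice. It kills coboundaries and identifies the $C_2$-algebra of $\W^P_\e$ with $\C[f+\fs^e]$.

Fix a basis of $\fs^f$ of joint eigenvectors of $\sigma$, $\fz$ and $x_0$. Then $\W^P_\e$ is freely generated by homogeneous elements $W^x$ with $\sym W^x=x$. For $x\in\fs^f_{-j}$ the weight of $W^x$ is $1+j$. We call a field \emph{charged} if its $\fz$-weight is nonzero.

\subsection{Modes}
All modules are twisted by $\sigma\exp(2\pi iL_0)$. The modes of the $W^x$, called \emph{generating modes}, are then indexed by a basis of the centralizer of $f$ in the twisted loop algebra. Such a mode is \emph{positive}, \emph{zero} or \emph{negative} if it lowers, preserves or raises the degree. The weight of a product of modes is the sum of the conformal weights of their fields. We order the generating modes with the negative ones on the left and the positive ones on the right, and let $p(\theta)$ be the number of ordered negative monomials of degree $\theta$.

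The Borcherds identity and induction on the weight give the usual straightening rule.
\begin{itemize}
\item[(S)] On vectors of bounded degree, a product of modes of weight $s$ equals a finite combination of ordered monomials of weight at most $s$, with coefficients independent of the module. Modulo lower weight, modes commute, modes of derivatives vanish, and a normally ordered product is the product of its fields.
\end{itemize}

Put $\sh(\theta)=\hgt\theta-\langle x_0,\theta\rangle$, where $\hgt$ is the height for $\hs$ and $\langle x_0,\delta\rangle=0$. This function descends to $\Theta$ and is positive on $\Theta_+\setminus0$. The number $\sh(\delta)$ does not depend on $P$.

\begin{lemma}\label{lem:weights}
A generating mode that lowers the degree by $\nu>0$ has weight at most $\sh(\nu)$. Equality holds for exactly one such mode if $\nu$ is simple, and for none otherwise. The same is true for modes that raise the degree by $\nu$.
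\end{lemma}
\begin{proof}
Let the mode correspond to a vector of $\hs_\nu^f$ with $x_0$-eigenvalue $-j$. Any root $\gamma$ occurring in this vector satisfies $\sh(\nu)=\hgt\gamma+j\geq1+j$. Equality means that the vector is a multiple of a Chevalley generator $e_i$ outside $\fl$, and these do commute with $f$. Finally, the $\mathfrak{sl}_2$-modules $\hs_{\pm\nu}$ are dual, hence isomorphic.
\end{proof}
The modes for which equality holds are called \emph{special}.

\subsection{Reduction of Verma modules}
Reverse the roots of $\fl^\sigma$ in the standard Borel subalgebra of $\hs$, and let $\rho'$ be the resulting Weyl vector of $\check\fg$. Let $\MM_\e(a)$ be the Verma module of level $\kappa$ and highest weight $a/\e_1-\rho'$ for this Borel subalgebra.

On $\MM_\e(a)$, and on $U$, we let the currents act through spectral flow by $x_0$. Thus a root vector $x\in\fs_j$ acts as $\sum x_nz^{-n-1+j}$. The fields $\psi,\psi^*,\Phi$ act on the Fock module whose vacuum is killed by all modes that lower the degree and by the modes of $\psi^*$ of degree zero. The tensor product is a twisted $\cC$-module, whose cohomology we denote by $\HDS(\MM_\e(a))$. Let $v$ be the product of the highest weight vector and the vacuum.

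\begin{lemma}\label{lem:reduction}\hspace{0mm}
\begin{enumerate}
\item[(i)] In degree $\theta$, $\HDS(\MM_\e(a))$ is finite-dimensional with Euler characteristic $p(\theta)$. In degree zero it is spanned by $v$.
\item[(ii)] The eigenvalues of the zero generating modes on $v$ define a finite surjective polynomial map $\chi^P_\e\colon\ft\to\C^{\dim\ft}$.
\item[(iii)] The fibres of $\chi^G_\e$ are the $W$-orbits.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) In a fixed degree, filter by the ghost number carried by the ghosts of degree zero. The first page is the homology of $\fl^\sigma_{>0}$, twisted by the character $f$. The coefficient module is a successive extension of free $U(\fl^\sigma_{>0})$-modules of rank one, indexed by the monomials in the creation operators of nonzero degree. So the first page has a finite basis indexed by these monomials. The number of creation operators of degree $\nu>0$, counted with signs, is
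\[
\dim\hs_{-\nu}-\dim(\hs_{-\nu})_{>0}-\dim(\hs_{\nu})_{>0}+\dim(\hs_{-\nu})_{1/2}=\dim\hs_{-\nu}^f .
\]

(ii) Among the modes of $\hat J^x$ $(x\in\fs_{\le0})$ and $\Phi$, those that do not raise the degree kill $v$, except for the zero modes of $\ft$. The latter act by $a/\e_1$ plus a constant. By the $x_0$-grading of $\fs_{\le0}$, an operator of degree zero involving $\fs_{<0}$ kills $v$. Hence all eigenvalues on $v$ are polynomial and can be computed after the Miura map. The leading terms of $\chi^P_\e$ are the coordinates of the point of the Kostant slice of $\fl^\sigma$ conjugate to $f+a/\e_1$. Their only common zero is $a=0$.

(iii) Let $\alpha$ be simple for the chosen Borel subalgebra, with $\alpha(a)/\e_1\in\Z_{>0}$. The embedding $\MM_\e(s_\alpha a)\subset\MM_\e(a)$ is given by a power of a root vector that pairs nontrivially with $f$. It therefore induces an isomorphism in degree zero. By Zariski density, $\chi^G_\e$ is $W$-invariant. Its leading terms generate $\C[\ft]^W$.
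\end{proof}

By (S) and (ii), the zero modes commute on singular vectors, and over an algebraically closed field every joint eigenvalue has the form $\chi^P_\e(a')$. We then say that the eigenvector has \emph{highest weight} $a'$. On $v$, the operator $rL_0$ acts by $-(a,a)/2\e_1\e_2$ and the currents of $\fz$ act by $\pr(a)/\e_1$, up to additive constants. So if a subquotient has a singular vector of degree $\theta$ and highest weight $a'$, then
\begin{equation}\label{eq:link}
(a',a')=(a,a)-2\e_1\e_2\,d(\theta),\qquad \pr(a-a')=\e_1\pr\theta .
\end{equation}

The entries of the \emph{Gram matrix} $\Gamma_\theta$ are the eigenvalues of $y_+y_-$ on $v$, where $y_+$ and $y_-$ run over the ordered positive and negative monomials of degree $\theta$. For a nonzero generating mode $y$ of weight $s$, put $\|y\|=s-\frac12$ if it is charged and $\|y\|=s-1$ otherwise. Extend $\|\cdot\|$ additively to monomials.

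\begin{lemma}\label{lem:degree}
The entry of $\Gamma_\theta$ at $(y_+,y_-)$ has degree at most $\|y_+\|+\|y_-\|$ in $a$. The resulting bound on the determinant is
\[
\deg\det\Gamma_\theta\le\sum_{b^\vee>0}\ \sum_{m\geq1}p(\theta-mb^\vee).
\]
\end{lemma}
\begin{proof}
Compute after the Miura map. Give cost $1$ to the zero modes of $\ft$, cost $\frac12$ to the modes of root vectors of $\fs_0$, and cost $0$ to the other modes of $\fh$ and to those of $\Phi$. Commutators do not increase the cost, so the total cost bounds the degree of an eigenvalue on $v$.

The root vectors of $\fs_0$ and the fields $\Phi$ are charged. Hence each term of top weight in a charged mode has a charged factor. Each such term in an uncharged nonzero mode has two charged factors or a nonzero mode of $\fh$. The remaining terms have weight smaller by at least one. This proves the first assertion.

A mode of weight $s$ corresponds to an $\mathfrak{sl}_2$-module of dimension $2s-1$. So the sum of $2\|y\|$ over the negative generating modes of degree $\nu$ is $\dim\hs_\nu$ if $\nu\notin\Z\delta$, and $\dim\hs_\nu-\dim\hs^f_\nu$ otherwise. In both cases it is the number of real roots of degree $\nu$. Each such mode occurs $\sum_{m\ge1}p(\theta-m\nu)$ times in the monomials of degree $\theta$.
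\end{proof}

\section{Translation by the basic representation}

\subsection{The translation property}
The diagonal currents in $V^\kappa(\fs)\otimes\cL$ have level $\kappa+1$, which corresponds to $\e'$. Let $\cK$ be their commutant. By the coset theorem, $\cK\simeq\W^G_{\e''}$ as graded vertex algebras \cite{ACL}; see also \cite[Theorem 1.3]{CN}. This algebra is simple \cite[Theorem 2.3]{AF}.

We grade $\cL$ by its standard weight minus the eigenvalue of $x_0$. We extend $\sym$ to $\cC\otimes\cL$ by projecting $\cL$ onto the vacuum. The next statement is the translation property of \cite{ACF}, in the equivariant form that we need.

\begin{proposition}\label{prop:urod}
There is a homomorphism $\W^P_{\e'}\otimes\cK\to\W^P_\e\otimes\cL$ that preserves $\sigma$, weights, charges and symbols, and for which
\[
\HDS(\MM_\e(a))\otimes U\simeq\HDS(\MM_\e(a)\otimes U).
\]
The symbol of an element of $\cK$ is the restriction to the slice of an invariant polynomial on $\fs$ that does not depend on $P$.
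\end{proposition}
\begin{proof}
The differential for the diagonal action on $\cC\otimes\cL$ is $\sd'=\sd+\Xi_{(0)}$, where $\Xi=\sum\psi^*_\beta\otimes e_\beta$ is summed over a basis of $\fs_{>0}$. By the PBW theorem, this complex is the tensor product of the diagonal $\cC_+$ and $\mathcal B=\cC_-\otimes\cL$. So its zeroth cohomology is $\ker\sd'\cap\mathcal B^0$. It receives commuting homomorphisms from $\W^P_{\e'}$ and $\cK$.

Let $\mathcal B_s^+$ be the part of $\mathcal B$ of weight $s$ that is invariant under $\sigma$ and $\fz$ and has positive $x_0$-eigenvalue in the factor $\cL$. With $\sd$ and the $0$-th product, $\mathcal B_1^+/\partial\mathcal B_0^+$ is a finite-dimensional nilpotent dg Lie algebra, and $\Xi$ is a Maurer--Cartan element in it. Its first cohomology vanishes, because $\partial$ is injective on $\mathcal B^+_0$ and $H^{>0}(\mathcal B,\sd)=0$. Hence $\Xi$ is gauge equivalent to zero. That is, there is $A\in\mathcal B_1^+$ such that $g=\exp A_{(0)}$ conjugates $\sd'$ to $\sd$.

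The automorphism $g$ maps $\ker\sd'\cap\mathcal B^0$ onto $\W^P_\e\otimes\cL$, which gives the homomorphism. On the complex of $\MM_\e(a)\otimes U$, the operator $A_{(0)}$ preserves the degree and raises the $x_0$-eigenvalue in $U$. It is thus locally nilpotent, and $g$ gives the stated isomorphism.

Next let $Y'\in\cL$ have positive standard weight. In
\[
(X'\otimes Y')_{(0)}(X\otimes Y)=\sum_jX'_{(-1-j)}X\otimes Y'_{(j)}Y,
\]
a vacuum component in $\cL$ requires $j\geq1$, and then the first factor lies in $C_2(\cC)$. So $\sym$ kills the images of $\Xi_{(0)}$ and $A_{(0)}$. Symbols can therefore be computed on the original cocycles, which proves the remaining assertions.
\end{proof}

\subsection{The branching rule}
Let $\F=\C(\ft)$. Let $\Omega$ be the operator $(\e_2-\e_1)\,rL_0^{\cK}$ minus its eigenvalue on $v\otimes u_0$, and put
\[
\mu(k,l)=(k,a)+\e_2N(k)+(\e_2-\e_1)l .
\]

\begin{proposition}\label{prop:branching}
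Over $\F$, the module $M^P_\e(a)=\HDS(\MM_\e(a))$ is simple. The ordered negative monomials applied to $v$ form a basis of it, and $\det\Gamma_\theta\neq0$. For a suitable isomorphism $\cK\simeq\W^G_{\e''}$, independent of $P$, the decomposition \eqref{eq:branching} holds. Its $k$-th summand begins in degree $\theta_k$, and $\Omega$ acts by $\mu(k,l)$ on the part where the second factor has degree $l\delta$.
\end{proposition}
\begin{proof}
\emph{Step 1.} The module $\MM_\e(a)\otimes U$ has a Verma flag whose factors are simple over $\F$ \cite{KK}. Hence it equals $\bigoplus_k\MM_{\e'}(a+\e_1k)\otimes B_k$, for $\cK$-modules $B_k$ with the characters of the $U_k$. Spectral flow does not affect $B_k$, and a change of Borel subalgebra acts on $(a,k)$ through $W$. The Sugawara formula gives the eigenvalues $\mu(k,l)$, and shows that the scalar subtracted in $\Omega$ is $(a,a)/2\e_2$ plus a constant. By Proposition \ref{prop:urod},
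\begin{equation}\label{eq:pre}
M^P_\e(a)\otimes U\simeq\bigoplus_kM^P_{\e'}(a+\e_1k)\otimes B_k .
\end{equation}

Suppose that a subquotient of $M^P_\e(a)$ has a singular vector $v'$ of degree $\theta$ and highest weight $a'$. By (S), $v'\otimes u_0$ is singular for $\W^P_{\e'}\otimes\cK$, with the same eigenvalues as the top vector of $M^P_\e(a')\otimes U$. By \eqref{eq:link}, $\Omega$ acts on it by $-\e_1d(\theta)$. So for some $k$ and $l\geq0$ with $\theta_k+l\delta\le\theta$,
\begin{equation}\label{eq:key}
(k,a)=-(d(\theta)-l)\,\e_1-(N(k)+l)\,\e_2 .
\end{equation}
For generic $a$ this forces $k=0$ and $l=d(\theta)=0$. If $P=G$, it follows that $\theta=0$. Thus $M^G_\e(a)$ is simple.

\emph{Step 2.} We identify $B_k$ by taking $P=G$; the screening operators below are those of \cite{ACL}. Now $x_0$ is the Weyl vector $\varrho$ of $\fs$. The Miura map lands in the Heisenberg algebra $\pi$ generated by $\mathsf b=\e_1\hat J|_{\fh}$, which has level $-\e_1\e_2$. Its image is the common kernel of the screening operators of momenta $-\e_1\beta_j$, and also of those of momenta $-\e_2\beta_j$ \cite{FF,AF}. A Fock vector of momentum $\lambda$ has conformal weight
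\begin{equation}\label{eq:cw}
-\langle\lambda,\lambda+2(\e_1+\e_2)\varrho\rangle/2\e_1\e_2 .
\end{equation}
The twisted Fock module $\mathcal F_\e(a)$ of momentum $a-(\e_1+\e_2)\varrho$ has highest weight $a$. Indeed, the proof of Lemma \ref{lem:reduction} gives this up to a translation of $a$, and $L_0$ shows that the translation is zero. By Step 1 and characters, $\mathcal F_\e(a)\simeq M^G_\e(a)$.

Let $J$ be the Heisenberg field of $\cL$. The fields $\mathsf b+\e_1J$ and $\mathsf b+\e_2J$ commute. They generate the Heisenberg algebras $\pi'$ and $\pi''$ attached to $\e'$ and $\e''$, and
\[
\pi\otimes\cL=\bigoplus_\beta\pi'_{\e_1\beta}\otimes\pi''_{\e_2\beta},
\]
where $\beta$ runs over the root lattice of $\fs$.

Let $\iota\colon\W^G_{\e'}\otimes\cK\to\mathcal B^0\to\pi\otimes\cL$ be the homomorphism obtained without applying $g$. The image of $A$ has a locally nilpotent zero mode on $\mathcal F_\e(a)\otimes U$, so we may use $\iota$ to compute this module. On $\W^G_{\e'}$, the map $\iota$ is the Miura map to $\pi'$ plus terms with $\langle\beta,\varrho\rangle<0$. The conformal vector goes to $\omega'+\sum_j\gamma_je^{-\beta_j}$, with $\omega'\in\pi'$ and all $\gamma_j\neq0$.

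Let $0\neq X\in\iota(\cK)$; it commutes with this vector. A component $X_\beta\neq0$ with $\langle\beta,\varrho\rangle$ maximal is killed by $L'_0$ and $L'_{-1}$. By \eqref{eq:cw} for $\e'$, and since $\e_1/\e_2\notin\Q$, we get $\langle\beta,\beta+2\varrho\rangle=0$. So $\beta=0$ or $\langle\beta,\varrho\rangle<0$. Thus $X$ is the sum of some $X_0\in\pi''$ and terms with $\langle\beta,\varrho\rangle<0$. The next component of the commutation relation is
\[
L'_{-1}X_{-\beta_j}+\gamma_j(e^{-\beta_j})_{(0)}X_0=0 .
\]
Projecting onto the top line of $\pi'_{-\e_1\beta_j}$, we find that $X_0$ is killed by the screening operator of momentum $-\e_2\beta_j$. Hence $X\mapsto X_0$ is a graded $\sigma$-equivariant homomorphism $\cK\to\W^G_{\e''}$. It is bijective by simplicity and characters.

Filter $\mathcal F_\e(a)\otimes U$ by $\langle k,\varrho\rangle$. On $U_k$ the zero mode of $J$ is $\varrho+k$, so the graded pieces are $\mathcal F_{\e'}(a+\e_1k)\otimes\mathcal F_{\e''}(a+\e_2k)$. Comparison with \eqref{eq:pre} gives $B_k\simeq M^G_{\e''}(a+\e_2k)$.

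\emph{Step 3.} Return to Step 1 with arbitrary $P$. Since $k=l=0$, the zero modes of $\cK$ and Lemma \ref{lem:reduction} (iii) give $a'\in Wa$. For generic $a$, \eqref{eq:link} now forces $\theta=0$. So $M^P_\e(a)$ is simple. The assertions about the basis and $\Gamma_\theta$ follow from (S) and Lemma \ref{lem:reduction} (i).
\end{proof}

By (S), the $\C[\ft]$-span of this basis is a submodule. This is the \emph{Verma module}, and regularity of vectors and specialization of $a$ always refer to it. The action of $\cK$ on $v\otimes u_0$ shows that
\begin{equation}\label{eq:central}
\chi^P_\e(a)=\chi^P_\e(a')\quad\Longrightarrow\quad a'\in Wa .
\end{equation}
A nonzero homomorphism between specialized Verma modules is injective. Indeed, their associated graded modules for the weight are free of rank one over the polynomial ring in the negative modes.

\subsection{Whittaker vectors}\label{sec:whittaker}
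Let $v^*$ be the covector dual to $v$. Define $w\in\prod_\theta M^P_\e(a)_\theta$ and the covector $w^*$ as follows. For ordered monomials $y_\pm$, the numbers $v^*(y_+w)$ and $w^*(y_-v)$ are $1$ if all factors are special, and $0$ otherwise. Then $w^*$ is regular in $a$, and $\Psi^P_\theta=w^*(w_\theta)$ is the entry of $\Gamma_\theta^{-1}$ at the two monomials of degree $\theta$ in special modes.

Let $\xi_+$ be the point of $f+\fs^e$ at which the basis vectors of $\fs^f$ having a special positive mode equal $1$ and the others vanish. Define $\xi_-$ in the same way with negative modes.

\begin{lemma}\label{lem:whittaker}
Let $X\in\W^P_\e\otimes\cL$ be homogeneous of weight $s$. Consider a mode of $X$ that lowers the degree by $\nu>0$, where $s\le\sh(\nu)$. It acts on $w\otimes u_0$ by the scalar $(\sym X)(\xi_+)$ if $s=\sh(\nu)$, and by zero otherwise. The same holds for $w^*\otimes u_0^*$, with modes that raise the degree and with $\xi_-$.
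\end{lemma}
\begin{proof}
By (S) and Lemma \ref{lem:weights}, we have $v^*(yw)=0$ for every product of modes $y$ that lowers the degree by $\theta$ and has weight less than $\sh(\theta)$. Apply this to the error terms that arise in ordering the product of an ordered positive monomial and one more positive mode. It follows that the special positive modes fix $w$ and that the other positive generating modes kill it.

Let $X\in\W^P_\e$, and expand its mode by (S). An ordered monomial acts nontrivially on $w$ only if its positive part consists of special modes. That part then has weight at least $\sh(\nu)$, so $s=\sh(\nu)$ and there are no other factors. This proves the assertion for $X\otimes1$.

In general, consider a term $X'\otimes Y$ of $X$, where $Y$ has standard weight $s_Y$. Consider also a basis vector $u\in U_k$ of degree $\theta=l\delta-k$. The component along $u$ involves a mode of $X'$ that lowers the degree by $\nu+\theta$, and $X'$ has weight $s-s_Y+\langle x_0,k\rangle$. For $u\neq u_0$,
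\[
\sh(\theta)-\langle x_0,k\rangle=\hgt(l\delta-k)>0 .
\]
So only $u=u_0$ and $s_Y=0$ contribute. For covectors we need the same inequality with $-x_0$ in place of $x_0$. It follows by applying the longest element of the Weyl group of $L$ to $k$.
\end{proof}

Consequently $w\otimes u_0$ and $w^*\otimes u_0^*$ satisfy the Whittaker conditions for $\W^P_{\e'}$. They also satisfy them for $\cK\simeq\W^G_{\e''}$, with some eigenvalues $\eta_\pm$ in place of $1$. Put $\eta_P=\eta_+\eta_-$.

Let $e_i,f_i\in\fs$ be the images of all the Chevalley generators of $\hs$. The point $\xi_+$ is a combination of the $f_i$ with nonzero coefficients. The Weyl element of the triple $(e,2x_0,f)$ takes $\xi_-$ to such a combination of the $e_i$. The torus with Lie algebra $\ft$ and the dilations together act transitively on either set of combinations. So Proposition \ref{prop:urod} gives
\begin{equation}\label{eq:eta}
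\eta_P\neq0\iff\eta_B\neq0 .
\end{equation}

Consider rational functions $A_\theta$ $(\theta\in\Theta_+)$, $F_l$ $(l\geq0)$ and $c_k$ $(k\in\Lambda)$ on $\ft$, with $A_0=F_0=c_0=1$. We extend $A$ and $F$ by zero, call $(A,F,c)$ a \emph{system}, and define its \emph{moments} for $q\geq0$ by
\begin{equation}\label{eq:moments}
\mathsf m^q_\theta=\sum_{\theta_k+\theta'+l\delta=\theta}c_k(a)\,A_{\theta'}(a+\e_1k)\,F_l(a+\e_2k)\,\mu(k,l)^q .
\end{equation}
A Whittaker vector or covector of a simple highest weight module is determined by its top component. Hence \eqref{eq:branching} shows that the degree $\theta$ part of $(w^*\otimes u_0^*)(\Omega^q(w\otimes u_0))$ is the moment $\mathsf m^q_\theta$ of the \emph{algebraic system}
\begin{equation}\label{eq:algsys}
A_\theta=\Psi^P_\theta(\e';\cdot),\qquad F_l=\eta_P^l\,\Psi^G_{l\delta}(\e'';\cdot),\qquad c_k .
\end{equation}
Here $c_k$ is the value of $w^*\otimes u_0^*$ on the projection of $w\otimes u_0$ to the top line of the $k$-th summand.

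\subsection{Poles}

\begin{proposition}\label{prop:poles}
The polynomial $\det\Gamma_\theta$ vanishes only on resonant hyperplanes. Hence $w$, the $\Psi^P_\theta$ and the moments of \eqref{eq:algsys} are regular along all other divisors. The $c_k$ are regular along non-integral divisors.
\end{proposition}
\begin{proof}
We treat $P=G$ first and then general $P$. In each case we use induction on $d(\theta)$, for all $\e$ at once. Let $a$ be the generic point of a prime divisor $H$ on which a Gram determinant vanishes. Then the specialized Verma module has a singular vector $v'$, of some degree $\theta>0$ and highest weight $a'$.

Over the local ring of $H$, filter the lattice $M^P_\e(a)\otimes U$ by its intersections with partial sums of \eqref{eq:branching}. The graded pieces are lattices in the summands. The vector $v'\otimes u_0$ gives a singular vector in the reduction of one of them, say the $k$-th, and \eqref{eq:key} holds on $H$.

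\emph{The case $k\neq0$.} Then $H$ is the hyperplane \eqref{eq:key}, and both coefficients on its right side are negative. So if $H$ is integral, it is resonant. Suppose it is not integral. By induction, the Gram matrices of both factors of the $k$-th summand are invertible along $H$ in degrees at most $\theta-\theta_k$. Our singular vector is therefore the top vector. By \eqref{eq:central}, $a+\e_1k=y(a+\e_2k)$ on $H$ for some $y\in W\setminus\{1\}$. Then $y$ is a reflection $s_\alpha$, we have $k=j\alpha^\vee$ with $j\in\Z$, and $\alpha(a)=-j(\e_1+\e_2)$. So $H$ is integral after all.

\emph{The case $k=0$.} Then $l=d(\theta)=0$. This is impossible for $P=G$, which proves the first assertion for $G$. In general we get $a'=ya$ with $y\in W$, and $\pr(a-ya)=\e_1\pr\theta\neq0$ on $H$.

Suppose $H=H_{\alpha,m,n}$. For real $z\in\fz$, the vector $y^{-1}z$ has the length of $z$ and differs from it by a multiple of $\alpha^\vee$. So it is $z$ or $s_\alpha z$, and therefore $y^{-1}=s_\alpha$ on $\fz$. This gives $n=0$ and $\theta=m\alpha^\vee>0$, so $H$ is resonant.

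Suppose $H$ is not integral. By the case $P=G$, the modules $M^G_{\e''}(a+\e_2k)$ stay simple on $H$. They are pairwise non-isomorphic, because an identity $a+\e_2k=y'(a+\e_2k')$ on $H$ with $k\neq k'$ would make $y'$ a reflection and $H$ integral. Thus
\begin{equation}\label{eq:split}
\text{the decomposition \eqref{eq:branching} splits the lattice along every non-integral divisor.}
\end{equation}
The embedding $M^P_\e(ya)\otimes U\subset M^P_\e(a)\otimes U$ then sends the summand $yk$ into the summand $k$. Hence $\theta+\theta_{yk}-\theta_k=\theta+k-yk\geq0$ for all $k\in\Lambda$. This forces $\pr\circ(1-y)=0$, a contradiction.

The assertion about $c_k$ follows from \eqref{eq:split}, which holds for every $P$.
\end{proof}

We say that a rational function on $\ft$ \emph{decays} if its degree is negative.

\begin{lemma}\label{lem:det}
Suppose that $\Psi^P_{mb^\vee}(\e;\cdot)$ has a pole along $H_{\alpha,m,n}$ whenever $m>0$ and $b=(\alpha,n)$ satisfies $b^\vee>0$. Then Theorem \ref{thm:det} holds for $(P,\e)$, the vector $w$ has at most simple poles, and $\Psi^P_\theta$ decays for $\theta\neq0$.
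\end{lemma}
\begin{proof}
On $H_{\alpha,m,n}$ there is a singular vector of positive degree at most $mb^\vee$, and it generates a Verma module. The function $p$ is monotone, since there is a generating mode in each simple degree. So $\Gamma_\theta$ has corank at least $p(\theta-mb^\vee)$ on this hyperplane.

These coranks already add up to the bound in Lemma \ref{lem:degree}. This proves the determinant formula. It also shows that each order of vanishing equals the corank, so $\Gamma_\theta^{-1}$ has at most simple poles. Finally, since the degree bound is attained, Cramer's rule gives $\deg\Psi^P_\theta\le-\|y_+\|-\|y_-\|<0$, where $y_\pm$ are the monomials of degree $\theta$ in special modes.
\end{proof}

\section{Parabolic bundles on the blow-up}

Let $S$ be $\PP^2$ or its blow-up $\widehat\PP^2$ at the origin, with exceptional curve $C$. We write $\ell_0$ also for its strict transform. Our convention is that $x^{-m}y^{-n}$ times a root vector for $-\alpha$ has weight $m\e_1+n\e_2-\alpha(a)$. Integrals are defined by localization in equivariant Chow groups \cite{EG}.

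\subsection{A model by torsion-free sheaves}
Fix a faithful representation $V$ of $G$. Torsion-free sheaves $\cE$ on $S$ with $c_1=0$, framed by $V$ along $\ell_\infty$, have a fine moduli space. For each $c_2$ it maps projectively to the Uhlenbeck space $\mathcal M_0$ of $SL(V)$ on $\PP^2$ \cite[Sections 2, 3]{NY}.

Choose tensors $t_j\in(V^*)^{\otimes n_j}$ whose joint $SL(V)$-orbit is closed with stabilizer $G$. We require that each $t_j$ extend from $\ell_\infty$ to a map $\cE^{\otimes n_j}\to\cO_S$. This is a closed condition. Indeed, such maps form a linear scheme over the moduli space, and restriction to $\ell_\infty$ is injective on its fibres, because $\cE$ is trivial on all lines near $\ell_\infty$.

The extension is constant along these lines, which sweep out a fibrewise dense open set in any family. It therefore lies in the closed orbit wherever $\cE$ is locally free. So our subscheme parametrizes framed sheaves with a $G$-structure on the locally free locus. By Hartogs' theorem, it suffices to give this structure outside a subset that is finite over the base.

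For each fundamental weight $\omega_i$ that is a character of $P$, choose a highest weight vector $v_i\in(V^*)^{\otimes m_i}$ of weight $\omega_i$. Let $Y^P(S)$ parametrize, for all degrees, sheaves as above together with maps
\[
s_i\colon\cE^{\otimes m_i}|_{\ell_0}\to\cO_{\ell_0}(\omega_i(\theta)\infty)
\]
that have leading term $x^{\omega_i(\theta)}v_i$ at $\infty$ and satisfy the Pl\"ucker relations of $G/P$ near $\infty$. Parabolic bundles form the open subscheme where $\cE$ is locally free and the $s_i$ are surjective. Let $X^P_\theta(S)$ be the closure of its part of degree $\theta$.

A family in $Y^P(S)$ over a punctured formal disc has a limit if and only if
\begin{equation}\label{eq:val}
\text{its image in $\mathcal M_0$ has a limit, and the $s_i$ extend near $\infty$.}
\end{equation}
Indeed, the $s_i$ are then defined outside a subset of codimension two, so they extend.

The space $\mathcal U^\theta_{G,P}$ is built from the Uhlenbeck space of $G$, which is finite over that of $SL(V)$, and from based quasi-maps to the affine partial flag scheme \cite{BFG}. It is empty unless $\theta\in\Theta_+$. A family of based maps has a limit as a based quasi-map exactly when it extends near the base point. So \eqref{eq:val} is also the condition for a family of parabolic bundles to have a limit in $\mathcal U^\theta_{G,P}$. The closure of the moduli space in $X^P_\theta(\PP^2)\times\mathcal U^\theta_{G,P}$ is therefore proper and birational over both factors, and
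\[
Z^P_\theta=\int_{X^P_\theta(\PP^2)}1 .
\]

\begin{lemma}\label{lem:geopoles}
The integral of any equivariant cohomology class over $X^P_\theta(S)$ is regular along non-resonant divisors. For $\theta\neq0$, the function $Z^P_\theta$ decays.
\end{lemma}
\begin{proof}
The poles lie on zero sets of characters of $T$. Take a character that involves $a$ and has a non-resonant zero set, and let $T'$ be the identity component of its kernel. By localization it suffices to show that the $T'$-fixed locus is proper.

Consider a $T'$-fixed point. The first obstruction to trivializing its $G$-bundle on the formal neighbourhood of $\ell_\infty$ is a $T'$-invariant element of some $H^1(\ell_\infty,\fg\otimes\cO(-j\ell_\infty))$. The weights of this space are $m\e_1+n\e_2-\alpha(a)$ with $m,n\geq1$ and $\alpha\in\Delta\cup\{0\}$. None of them vanishes on $T'$, so the bundle is trivial on the formal neighbourhood. Since $\ell_\infty$ is ample in $\PP^2$, the reflexive extension of the bundle to $\PP^2$ is trivial.

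The reduction is then a $T'$-fixed based map to $G/P$. Its first non-constant Taylor coefficient at $\infty$ would be invariant, in a space with weights $m\e_1-\alpha(a)$ where $m\geq1$ and $\alpha^\vee>0$. So the map is constant. As $T'$ surjects onto $(\C^*)^2$, the image of our point in $\mathcal M_0$ is the vertex, and $s_i=x^{\omega_i(\theta)}v_i$. Properness follows from \eqref{eq:val}.

For the last assertion, let $X$ be a component of $X^P_\theta(\PP^2)$. A $T_G$-fixed parabolic bundle on $\PP^2$ is trivial, so $\dim X^{T_G}<\dim X$. By localization, there is a product $R$ of characters involving $a$ with $R\cdot[X]=\sum_jg_j(a)\gamma_j$, where the $\gamma_j$ are $(\C^*)^2$-equivariant classes on $X^{T_G}$. Comparing dimensions gives $\deg g_j<\deg R$.
\end{proof}

\subsection{Localization on the blow-up}
For $k\in\Lambda$, let $E_k$ be the product of the factors $m\e_1+n\e_2-\alpha(a)$ over all $b=(\alpha,n)$ and $m\in\Z$ such that, with $s=m+n+\alpha(k)$,
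\begin{equation}\label{eq:E}
(b^\vee>0,\ m>0,\ s\le0)\qquad\text{or}\qquad(b^\vee\le0,\ m\le0,\ s>0).
\end{equation}
This is a finite product, and $E_0=1$. The \emph{geometric system} is
\begin{equation}\label{eq:geosys}
A^\circ_\theta=Z^P_\theta(\e';\cdot),\qquad F^\circ_l=Z^G_{l\delta}(\e'';\cdot),\qquad c^\circ_k=1/E_k .
\end{equation}

\begin{proposition}\label{prop:blowup}
The moments of \eqref{eq:geosys} are integrals of equivariant classes over $X^P_\theta(\widehat\PP^2)$. In particular, they are regular along non-resonant divisors.
\end{proposition}
\begin{proof}
\emph{Step 1: fixed points.} The curve $C$ has two fixed points, $p_1\in\ell_0$ and $p_2$, with tangent weights $\e'$ and $\e''$. Let $\mathbb A_i\simeq\C^2$ be the invariant chart centred at $p_i$.

At a $T$-fixed point of $Y^P(\widehat\PP^2)$, the torus $T_G$ acts on the $G$-bundle underlying $\cE^{\vee\vee}$ and reduces its structure group to $T_G$. So this bundle is the bundle $\mathcal P_k$ induced from $\cO(C)$ by some $k\in\Lambda$. With its standard reduction, $\mathcal P_k$ has degree $\theta_k$. On $\mathbb A_i$ it is trivial, with equivariant parameter $a+\e_ik$.

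The fixed point therefore lies in the closed subscheme $\widehat Q_k$ of subsheaves of $V_{\mathcal P_k}$ with quotient supported at $p_1,p_2$ and with $s_i=x^{\omega_i(\theta)}v_i$. Compactify $\mathbb A_i$ to a plane $S_i$, and define $Q_1\subset Y^P(S_1)$ and $Q_2\subset Y^G(S_2)$ in the same way from the trivial bundle. Then $\widehat Q_k=Q_1\times Q_2$.

Let $\fa\subset\mathrm{ad}\,\mathcal P_k(-\ell_\infty)$ consist of the sections that lie in the Lie algebra of $[P,P]$ along $\ell_0$. It is a sum of toric line bundles. Consider the monomial $x^{-m}y^{-n}$ in the summand of $-\alpha$. It has a pole along the strict transform of the $y$-axis if $m>0$, along $C$ if $s>0$, along $\ell_0$ if $b^\vee>0$, and along $\ell_\infty$ if $m+n\le0$.

These four conditions can neither all hold nor all fail, so $H^0(\fa)=H^2(\fa)=0$. The monomial contributes to $H^1$ when the conditions hold on exactly two opposite divisors, which is \eqref{eq:E}. The Cartan summands have no cohomology. Thus $\mathcal N_k=H^1(\widehat\PP^2,\fa)$ has Euler class $E_k$. The analogous sheaves $\fa$ on $S_1$ and $S_2$ have no cohomology.

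\emph{Step 2: a formal product.} We claim that the completion of $Y^P(\widehat\PP^2)$ along $\widehat Q_k$ is equivariantly isomorphic to that of
\[
Y^P(S_1)\times Y^G(S_2)\times\mathcal N_k\quad\text{along}\quad Q_1\times Q_2\times0,
\]
compatibly with the universal objects over $\mathbb A_1$ and $\mathbb A_2$.

Let a circle denote the removal of the points $p_i$. Take a ring with a nilpotent ideal $I$. On a punctured surface, deformations of the standard object that are trivialized modulo $I$ are torsors under $\exp(\fa\otimes I)$.

For a rational $T$-module $D$, a \emph{family with base $D$} assigns a \v Cech cocycle of this kind to each element of $D\otimes I$, equivariantly and naturally in $I$. It is a sequence of $T$-linear maps from the spaces $\mathrm{Sym}^jD$ to the \v Cech cochains of $\fa$, for a fixed invariant affine cover. The functors $\mathrm{Hom}_T(\mathrm{Sym}^jD,-)$ are exact, even if $\dim D=\infty$. So the usual induction on $j$ gives the following.
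\begin{enumerate}
\item[(a)] If $H^0(\fa)=H^2(\fa)=0$, there is a family with base $H^1(\fa)$ whose linear term induces the identity. It identifies $H^1(\fa)\otimes I$ with the groupoid of torsors.
\item[(b)] If the linear term of a family surjects onto $H^1(\fa)$, then every family is isomorphic to a pull-back of it by an equivariant formal map.
\end{enumerate}
By the local cohomology sequence, (a) applies to $(\widehat\PP^2)^\circ$ and to the $S_i^\circ$. The same sequence gives $H^1(S_i^\circ,\fa)=H^1(\mathbb A_i^\circ,\fa)$ and an exact sequence
\[
0\to\mathcal N_k\to H^1((\widehat\PP^2)^\circ,\fa)\to H^1(\mathbb A_1^\circ,\fa)\oplus H^1(\mathbb A_2^\circ,\fa)\to0 .
\]
Apply (b) on each $\mathbb A_i^\circ$, and add an equivariant linear projection onto $\mathcal N_k$. We obtain a formal map
\[
H^1((\widehat\PP^2)^\circ,\fa)\to H^1(S_1^\circ,\fa)\times H^1(S_2^\circ,\fa)\times\mathcal N_k ,
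\]
together with isomorphisms between the universal families over the $\mathbb A_i^\circ$. Its linear term is bijective, so it is invertible.

Now consider a point of $Y^P(\widehat\PP^2)$ that lies in $\widehat Q_k$ modulo $I$. It consists of a torsor on $(\widehat\PP^2)^\circ$ and, for each $i$, a flat extension of the sheaf from $\mathbb A_i^\circ$ to $\mathbb A_i$. These extensions must reduce to points of $Q_i$, and the maps defining the reduction must extend across $p_1$. Points of the product have the same description. This proves the claim.

\emph{Step 3: the integral.} The sheaf $\mathcal Ext^1(\cE,\cO)$ and the cokernels of the $s_i$ are finite over $Y^P(S)$ and commute with base change. Let $\mathcal J$ be the annihilator of their direct images. The ideal of the closure of the locus of parabolic bundles is the $\mathcal J$-power torsion, which commutes with completion. So Step 2 identifies the formal neighbourhood of the fixed locus in $X^P_\theta(\widehat\PP^2)$ with that in
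\[
\coprod_{\theta_k+\theta'+l\delta=\theta}X^P_{\theta'}(S_1)\times X^G_{l\delta}(S_2)\times\mathcal N_k .
\]
By specialization to the normal cone of the fixed subscheme, the localized fundamental classes agree.

Finally, let $\mathrm{tr}_V(a^2)=n_V(a,a)$. On the component $(k,\theta',l)$ of the fixed locus,
\[
\mathrm{ch}_2(\cE)/n_V=\tfrac12\bigl(a+k[C],a+k[C]\bigr)-d(\theta')[p_1]-l[p_2].
\]
We have $\int_C[C]=-1$, $\int_C[C]^2=-\e_1-\e_2$ and $\int_C[p_i]=\e_i$. So the class $-n_V^{-1}\int_C\mathrm{ch}_2(\cE)-\e_1d(\theta)$ restricts to $\mu(k,l)$. The integral of its $q$-th power is $\mathsf m^q_\theta$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:det}}\label{sec:proof}

\subsection{Cancellation of poles}
Fix a divisor $H$, and group the terms of \eqref{eq:moments} by the restriction of $\mu(k,l)$ to $H$. Suppose that all moments have a pole of order at most $t$ along $H$. Then so does the sum over each group, by the Chinese remainder theorem for polynomials over the local ring of $H$.

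Let $H=H_{\alpha,m,n}$, $b=(\alpha,n)$ and $s=m+n+\alpha(k)$. If $\mu(k',l')=\mu(k,l)$ on $H$, then $k'=k-j\alpha^\vee$ with $j\in\Z$. Comparing the coefficients of $\e_1$ and $\e_2$ gives $l'=l-r_\alpha mj$ and $j\in\{0,s\}$. So the group of $(k,\theta,l)$ has at most one other member, its \emph{partner}
\[
(k-s\alpha^\vee,\ \theta-sb^\vee,\ l-r_\alpha ms).
\]
The two values of $\mu$ differ by a function with a simple zero on $H$.

We use this in two ways. First, take $m\geq0$, $s\geq1$ and $b=(\alpha,n)$ with $b^\vee\geq0$. Let $k$ satisfy $\alpha(k)=s+m-n$; such a $k$ exists whenever $s+m-n$ is even. Put $k'=k-s\alpha^\vee$. The hyperplane $H=H_{\alpha,-m,n}$ is not resonant. So for both systems, and all $\theta$ and $l$,
\begin{equation}\label{eq:R}
\begin{split}
&c_k\,A_{\theta+sb^\vee}(a+\e_1k)\,F_l(a+\e_2k)\\
&\qquad+c_{k'}\,A_\theta(a+\e_1k')\,F_{l+r_\alpha ms}(a+\e_2k')\quad\text{is regular along }H .
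\end{split}
\end{equation}
Here $H+\e_1k$ is the hyperplane $H_{\alpha,s,n}$ for $\e'$, and $H+\e_2k'$ is $H_{-\alpha,m,s}$ for $\e''$. If $m>0$ and $b^\vee>0$, then neither $E_k$ nor $E_{k'}$ vanishes on $H$.

Second, put $\rho_k=c_kE_k$ for the algebraic system.

\begin{lemma}\label{lem:order}
If $H$ is not resonant, then $\ord_H\rho_k\geq0$. If $w$ has at most simple poles, the same holds for a resonant $H=H_{\alpha,m,n}$ with $m>0$ and $m+n+\alpha(k)\le0$.
\end{lemma}
\begin{proof}
For non-integral $H$ this is Proposition \ref{prop:poles}. For integral $H$, the order of the pole of $c_k$ is at most that of the moments, plus one if $(k,0,0)$ has a partner with non-negative degrees. Such a partner exists exactly when the second alternative in \eqref{eq:E} holds for one of the labels $\pm(\alpha,m,n)$ of $H$. In the resonant case the first alternative supplies one more factor of $E_k$.
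\end{proof}

\begin{lemma}\label{lem:georesidue}
If $m>0$ and $b=(\alpha,n)$ satisfies $b^\vee>0$, then $Z^P_{mb^\vee}$ has a pole of order exactly one along $H_{\alpha,m,n}$.
\end{lemma}
\begin{proof}
Use \eqref{eq:R} for the geometric system, with $\theta=l=0$ and $m\geq1$. First let $P=G$ and $n=0$. Then $E_k$ has a simple zero on $H$ and $E_{k'}$ has none. This proves the assertion for $G$ and all labels $(m,s)$ with $m+s$ even.

If $m+s$ is odd, the relation with $n=1$ reduces the label $(m,s)$ to $(s,1)$. If necessary, a second application reduces $(s,1)$ to $(1,1)$. This settles $P=G$. For general $P$ and the label $(s,n)$, apply \eqref{eq:R} with $m\equiv s+n\pmod 2$.
\end{proof}

\subsection{Comparison of the two systems}
A character $\tau$ of $\Theta$ \emph{rescales} a system to $(\tau(\theta)A_\theta,\ \tau(\delta)^lF_l,\ \tau(\theta_k)c_k)$. This preserves \eqref{eq:R} and Lemma \ref{lem:order}.

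\begin{proposition}\label{prop:compare}
Fix $P$.
\begin{enumerate}
\item[(I)] Suppose that for every $\e$ the algebraic system can be rescaled so that $A=A^\circ$. Then also $F=F^\circ$.
\item[(II)] Suppose that for every $\e$ it can be rescaled so that $F=F^\circ$. Then $A=A^\circ$ after a further rescaling.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\zeta=\e_2$ in case (I) and $\zeta=\e_1$ in case (II).

\emph{Step 1: $\rho$ is a cocycle.} Fix $k$ and $\alpha$. Use \eqref{eq:R} with $s=1$, $\theta=l=0$ and large $m,n$ satisfying $m-n=\alpha(k)-1$. This gives infinitely many parallel hyperplanes $H$, and a nonzero rational function is a unit along almost all of them.

By Lemma \ref{lem:georesidue}, $c_k\neq0$ implies $c_{k'}\neq0$ in case (I), and $c_{k'}\neq0$ implies $c_k\neq0$ in case (II). Since $c_0=1$, no $c_k$ is zero. Both terms of \eqref{eq:R} therefore have simple poles along almost all these $H$. Dividing the residues for the two systems gives, on $H$,
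\[
\rho_k(a)\,\frac{A_{b^\vee}}{A^\circ_{b^\vee}}(a+\e_1k)=\rho_{k-\alpha^\vee}(a)\,\frac{F_{r_\alpha m}}{F^\circ_{r_\alpha m}}(a+\e_2k-\e_2\alpha^\vee).
\]
One of the two fractions equals $1$. In the variable $a+\zeta k$, the other fraction and the hyperplane depend only on $m$ in case (I), and only on $n$ in case (II). Hence $\rho_{k-\alpha^\vee}/\rho_k$, as a rational function of $a+\zeta k$, is independent of $k$. It follows that
\begin{equation}\label{eq:cocycle}
\rho_{k_1+k_2}(a)=\rho_{k_1}(a)\,\rho_{k_2}(a+\zeta k_1).
\end{equation}
In particular $\ord_H\rho_k=-\ord_{H+\zeta k}\rho_{-k}$ for every divisor $H$. By Lemma \ref{lem:order},
\begin{equation}\label{eq:unit}
\ord_H\rho_k=0\quad\text{if neither $H$ nor $H+\zeta k$ is resonant.}
\end{equation}

\emph{Step 2: Lemma \ref{lem:det} applies to $P$.} In case (I) its hypothesis is Lemma \ref{lem:georesidue}. In case (II), take \eqref{eq:R} with $\theta=l=0$, $m>0$ and $b^\vee>0$. Neither $H$ nor $H+\e_1k'=H_{\alpha,-n-s,n}$ is resonant. So $c_{k'}$ is a unit along $H$ by \eqref{eq:unit}, and the second term has a pole. As $c_k$ is regular along $H$, the function $A_{sb^\vee}$ has a pole along $H_{\alpha,s,n}$. Since $\e'$ is arbitrary, the hypothesis holds for all parameters. In both cases $w$ has at most simple poles.

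\emph{Step 3: $\rho$ is a character.} Let $H=H_{\alpha,m,n}$ be resonant with $m>0$, and choose $k$ with $\alpha(k)\ll0$. Then $H+\zeta k$ is not resonant. Lemma \ref{lem:order} gives $\ord_H\rho_k\geq0$ and $\ord_{H+\zeta k}\rho_{-k}\geq0$, so both orders are zero.

Thus every divisor has a non-resonant translate that is reached with order zero. By \eqref{eq:cocycle} and \eqref{eq:unit}, all orders $\ord_H\rho_k$ vanish. So each $\rho_k$ is a constant, and $\rho$ is a character of $\Lambda$.

\emph{Step 4: $\rho$ can be made trivial.} We again take $\theta=l=0$. In case (I), use \eqref{eq:R} with $m=0$, $n=s=1$ and $k=0$. Both $A^\circ_{b^\vee}+c_{-\alpha^\vee}$ and $A^\circ_{b^\vee}+c^\circ_{-\alpha^\vee}$ are regular along $H$, while $A^\circ_{b^\vee}$ is not. So $\rho=1$.

In case (II), let $\alpha$ be a root of $L$, and take $n=0$, $m=s=1$ and $k=\alpha^\vee$. The same reasoning, applied to $c_{\alpha^\vee}+F^\circ_{r_\alpha}$, gives $\rho_{\alpha^\vee}=1$. So $\rho$ defines a character of $\Theta$ that is trivial on $\delta$. Rescaling by it leaves $F$ unchanged and gives $c=c^\circ$.

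\emph{Step 5: conclusion.} In case (II) we show $A_\nu=A^\circ_\nu$ by induction on $\nu$. Given a hyperplane $H_{\alpha,s,n}$ that is resonant for $\e'$, with $s>0$, choose $m\geq1$ with $m\equiv s+n\pmod2$. Subtract the relations \eqref{eq:R} for the two systems, with $l=0$ and $\theta=\nu-sb^\vee$. The second terms agree by induction, so $A_\nu-A^\circ_\nu$ is regular along this hyperplane. It has no other poles, by Proposition \ref{prop:poles} and Lemma \ref{lem:geopoles}. It decays, by Lemmas \ref{lem:det} and \ref{lem:geopoles}. Hence it is zero.

In case (I), given $m,s\geq1$, choose $n\geq1$ with $n\equiv m+s\pmod2$, and take $\theta=0$. The relation with $l=0$ shows that $F_{r_\alpha ms}$ has a pole along $H_{-\alpha,m,s}$. So Lemma \ref{lem:det} applies to $G$, and $F_l$ decays for $l>0$. The relations with general $l$ show by induction, as before, that $F_l-F^\circ_l$ has no poles. Hence it is zero.
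\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:det}]
For $P=B$, the module $M^B_\e(a)$ is the Verma module $\MM_\e(a)$ of $\hs$, and the special modes are the Chevalley generators. Braverman's theorem \cite[Section 3]{Br} states, for every simple $G$, that $Z^B_\theta$ is the norm of the degree $\theta$ component of its Whittaker vector, up to a character of $\Theta$. So Proposition \ref{prop:compare} (I) applies to $B$. It shows that $\eta_B\neq0$, and that Theorem \ref{thm:main} holds for $G$ at the parameter $\e''$, which is arbitrary.

Now let $P$ be any parabolic subgroup. By \eqref{eq:eta} we have $\eta_P\neq0$. By the case of $G$, the system \eqref{eq:algsys} can therefore be rescaled so that $F=F^\circ$. Proposition \ref{prop:compare} (II) gives Theorem \ref{thm:main} for $P$ at the parameter $\e'$, which is again arbitrary. Theorem \ref{thm:det} follows from Theorem \ref{thm:main} and Lemmas \ref{lem:georesidue} and \ref{lem:det}.
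\end{proof}

\end{document}
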